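# Weak approximation and Hopf degree estimates for fractional Sobolev maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<s<1$. We prove that smooth maps are weakly dense in $W^{s,p}((0,1)^n,N)$ for every closed connected manifold $N$ if and only if $sp\le 1$ or $sp\ge n$. The new cases are those where $sp$ is an integer. The main tool is a stopping-time theorem: for $m\ge2$, every continuous map $\mathbb S^m\to N$ is homotopic to one whose $m$-energy is controlled by the number of disjoint balls on which the original map oscillates. It also gives the sharp Hopf degree estimate in $W^{s,m/s}$ for all $s\in(0,1)$, answering questions of Van Schaftingen and of Park and Schikorra.

## 1. Introduction

Throughout, $N\subset\mathbb R^\nu$ is a closed connected smooth submanifold, $I^n=(0,1)^n$, and $m\ge2$ is an integer. For a map $u$ from an $n$-dimensional domain $\Omega$ to $N$, put
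$$
E_{s,p}(u)=\iint_{\Omega\times\Omega}\frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}\,dx\,dy,\qquad
G_\varepsilon(u)=\iint_{|u(x)-u(y)|>\varepsilon}\frac{dx\,dy}{|x-y|^{n+m}} .
$$
If $sp=m$, then $E_{s,p}(u)\ge\varepsilon^pG_\varepsilon(u)$ and
$$
E_{s,p}(u)=p\int_0^{\operatorname{diam}N}\varepsilon^{p-1}G_\varepsilon(u)\,d\varepsilon. \tag{1}
$$

### The weak approximation problem

Smooth maps are *weakly dense* in $W^{s,p}(I^n,N)$ if every element is the a.e. limit of a sequence of smooth $N$-valued maps that is bounded in $W^{s,p}$. For $p>1$ this is sequential density in the weak topology. The following was known.

* Strong density holds if $sp<1$ or $sp\ge n$; see [BM1].
* If $1<sp<n$ is not an integer, weak density fails for $N=\mathbb S^k$ with $k=\lfloor sp\rfloor$. This is the classical degree obstruction: bounded sequences subconverge uniformly on generic $k$-dimensional cube boundaries; see [B1, BPV].
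* Bethuel [B2] disproved weak density in $W^{1,3}(I^n,\mathbb S^2)$ for $n\ge4$. Detaille and Van Schaftingen [DV] found counterexamples for every integer $2\le sp<n$, **provided $s\ge1$**.
* For $sp=1$ and $s<1$, Rivière [R2] proved weak density for $H^{1/2}$ maps into $\mathbb S^1$. See [BM2] for circle-valued maps and [GM] for related results under hypotheses on $\pi_1(N)$.

To our knowledge, no counterexample with $s<1$ and $sp\in\mathbb N$ was known, and the case $sp=1$ was open for general targets. The results for $s=1$ do not transfer, because a bounded sequence in $W^{s,m/s}$ need not be bounded in $W^{1,m}$.

**Theorem 1.** *Let $n>m\ge2$. Let $N=\mathbb T^{m+1}\#\mathbb T^{m+1}$, or let $N=\mathbb S^{2k}$ and $m=4k-1$. There are $\varepsilon>0$ and*
$$u\in W^{1,m}(I^n,N)\subset\bigcap_{0<s<1}W^{s,m/s}(I^n,N)$$
*such that $G_\varepsilon(u_j)\to\infty$ whenever $u_j\in C(I^n,N)$ and $u_j\to u$ a.e. In particular, $E_{s,m/s}(u_j)\to\infty$ for every $s\in(0,1)$.*

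**Theorem 2.** *Let $1<p<\infty$ and let $N$ be arbitrary. Every $u\in W^{1/p,p}(I^n,N)$ is the a.e. limit of maps $u_j\in C^\infty([0,1]^n,N)$ with $\limsup_j E_{1/p,p}(u_j)\le C(n,p,N)\,E_{1/p,p}(u)$.*

With the first two known facts, these theorems give the following classification.

**Corollary 3.** *Let $0<s<1$ and $1\le p<\infty$. Smooth maps are weakly dense in $W^{s,p}(I^n,N)$ for every $N$ if and only if $sp\le1$ or $sp\ge n$.*

We do not characterize the individual targets for which weak density holds at a given integer $sp\geq2$.

### Homotopy estimates

The Brouwer degree of $f:\mathbb S^m\to\mathbb S^m$ is controlled by $E_{s,m/s}(f)$ for all $s$ [BBM], and by $G_\varepsilon(f)$ for small $\varepsilon$ [BBN]. For the Hopf invariant $H$ of $f:\mathbb S^m\to\mathbb S^{2k}$, $m=4k-1$, one has Rivière's inequality ([R1]; see [SV] for general $k$)
$$
|H(f)|\le C\Big(\int_{\mathbb S^m}|Df|^m\Big)^{1+1/m}. \tag{2}
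$$
Van Schaftingen [V] asked for a fractional version. Schikorra and Van Schaftingen [SV] proved one for $s\ge1-\frac1{4k}$.

More generally, let $N$ be simply connected and let $\chi:\pi_m(N)\to\mathbb R$ be a homomorphism. The integral formulas of Hardt and Rivière [HR] give $|\chi(f)|\le C(\int|Df|^m)^{1+L/m}$ for an integer $L=L(\chi)$. Park and Schikorra [PS] proved the fractional analogue above a positive threshold for $s$, and asked whether the threshold can be removed.

For a continuous $f:\mathbb S^m\to N$, define
$$
\mathcal E[f]=\inf\Big\{\int_{\mathbb S^m}|Dg|^m:\ g\text{ Lipschitz and homotopic to }f\Big\}.
$$

**Theorem 4.** *There are $\varepsilon_0,C>0$, depending only on $m\geq 2$ and $N$, such that for all continuous $f:\mathbb S^m\to N$, all $0<\varepsilon\le\varepsilon_0$ and all $0<s<1$,*
$$
\mathcal E[f]\le C\varepsilon^mG_\varepsilon(f),\qquad \mathcal E[f]\le C^{1/s}(1-s)E_{s,m/s}(f).
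$$
*After minimizing the right sides over the homotopy class, the reverse inequalities hold with constants of the same form.*

Applying the first-order estimates to the maps $g$ in the definition of $\mathcal E[f]$ answers both questions.

**Corollary 5.** *For all $0<s<1$ and $0<\varepsilon\le\varepsilon_0$,*
$$
|H(f)|\le C^{1/s}\big((1-s)E_{s,m/s}(f)\big)^{1+1/m},\qquad |H(f)|\le C\big(\varepsilon^mG_\varepsilon(f)\big)^{1+1/m}.
$$
*The same bounds hold for every $\chi$ as above, with exponent $1+L/m$.*

The exponent $1+1/m$ is optimal by the examples in [SV]. The factors $1-s$ and $\varepsilon^m$ are optimal by the last assertion of Theorem 4.

### Method

Our argument resembles the scheme that Lorist and Wagenaar [LW] use for weighted fractional Poincaré–Sobolev inequalities. They dominate a function by its oscillations on a stopping family, apply an unweighted Poincaré inequality on each member, and sum. Here the object dominated is a homotopy class. As in [LW], a nonlocal difference function replaces the gradient (Section 3), and dyadic telescoping drives Section 4.

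Averaging and projecting away from a bad set goes back to [BBM]. Conformal stretching of necks is standard in bubbling analysis; compare [V]. Our count of scales is akin to well-separated pair decompositions [CK]. The targets and periodic maps in Section 3 are those of [DV], and the logarithmic divergence there is the branched transport phenomenon found in [B2].

**Conventions.** Fix $\iota>0$ such that the nearest-point projection $\Pi$ onto $N$ is smooth, with $|D\Pi|\le2$, on the closed $\iota$-neighbourhood of $N$. Two maps into $N$ at uniform distance at most $\iota$ are then homotopic. For locally Lipschitz $v$, $|Dv|$ is the pointwise Lipschitz constant. On $\mathbb S^m$, $d$ is the geodesic distance and $d_P=d(\cdot,P)$, with $d_\emptyset=\infty$. Constants $C_m$ depend only on $m$.

## 2. Proof of Theorem 4

We fix $\delta=\delta(m,N)>0$ so small that the finitely many conditions of the form $C_m\delta\le\iota$ used below hold. Put
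$$
\operatorname{MO}(f,B)=\frac1{|B|^2}\int_B\int_B|f(x)-f(y)|\,dx\,dy .
$$
A geodesic ball $B$ of radius at most $1$ is *bad* for $f$ if $\operatorname{MO}(f,B)>\delta$.

### 2.1 Stopping balls

For $0<\tau\le1$, let $F(x,\tau)$ be the average of $f$ with respect to the weight $(\tau-d(x,y))_+\,dy$, and let $F(x,0)=f(x)$. The normalized weight is supported in $\overline B(x,\tau)$ and bounded by $C_m\tau^{-m}$. Its local Lipschitz constant in $(x,\tau)$ is at most $C_m\tau^{-m-1}$. Subtracting the mean of $f$ over $B(x,\tau)$ gives
$$
\operatorname{dist}(F(x,\tau),N)+\tau|DF(x,\tau)|\le C_m\operatorname{MO}(f,B(x,\tau)). \tag{3}
$$

**Lemma 6.** *Let $f\in C(\mathbb S^m,N)$ and $0<r\le1$. There is a finite family of disjoint bad balls of radii at most $r$, with set of centres $P$, such that*
$$v(x)=\Pi\big(F(x,\tfrac13\min\{r,d_P(x)\})\big)$$
*is continuous, homotopic to $f$, and locally Lipschitz off $P$, with*
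$$
|Dv|\le \frac{C_m\delta}{\min\{r,d_P\}} .
$$

*Proof.* By uniform continuity, the radii of bad balls are bounded below. Successively choose a bad ball of radius at most $r$, disjoint from those already chosen, whose radius is less than twice the infimum of the available radii. The process stops after finitely many steps.

Any bad ball $B(x,\tau)$ with $\tau\le r$ meets a chosen ball, and the first one it meets has radius less than $2\tau$. Hence $d_P(x)<3\tau$. So $B(x,\tau)$ is not bad when $\tau\le t(x):=\frac13\min\{r,d_P(x)\}$.

By (3), $\Pi(F(x,\lambda t(x)))$, $0\le\lambda\le1$, is a homotopy from $f$ to $v$. The gradient bound also follows from (3), since $t$ is Lipschitz. ∎

### 2.2 Removing the necks

The integral $\int d_P^{-m}$ diverges near $P$, and it is also large around tight clusters of points of $P$. Both contributions can be removed by a homotopy.

**Proposition 7.** *Let $P\subset\mathbb S^m$ be finite and nonempty. Suppose that $v\in C(\mathbb S^m,N)$ is locally Lipschitz off $P$ and $|Dv|\le\iota/(5d_P)$. Then $\mathcal E[v]\le C\,\#P$.*

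*Proof.* **Step 1: necks.** For each nonempty $K\subset P$, choose $a_K\in K$ and put
$$\alpha_K=\operatorname{diam}K,\qquad \beta_K=\min\{1,d(K,P\setminus K)\}.$$
Call $K$ a *cluster* if $64\alpha_K<\beta_K$. Every singleton is a cluster. For a cluster, set
$$
A_K=\{4\alpha_K<d(\cdot,a_K)<\beta_K/4\},\qquad A_K'=\{8\alpha_K<d(\cdot,a_K)<\beta_K/8\}.
$$
Let $x\in A_K$ and $t=d(x,a_K)$. Points of $K$ are at distance between $3t/4$ and $5t/4$ from $x$. The other points of $P$ are at distance more than $3t$. Therefore
$$
\tfrac34t\le d_P(x)\le t,\qquad K=\{q\in P:d(x,q)<2d_P(x)\}. \tag{4}
$$
Thus $x$ determines $K$, so the annuli $A_K$ are pairwise disjoint.

**Step 2: the rest of the sphere.** Let $T=\mathbb S^m\setminus(P\cup\bigcup_KA_K')$. We claim that
$$
\int_Td_P^{-m}\le C_m\,\#P. \tag{5}
$$
Let $x\in T$ with $\varrho=d_P(x)<1/20$, and let $q\in P$ be nearest to $x$. Then some $q'\in P$ satisfies
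$$
\varrho/20\le d(q,q')\le20\varrho. \tag{6}
$$
Otherwise $K=P\cap B(q,\varrho/20)$ has $\alpha_K\le\varrho/10$ and $\beta_K>19\varrho$, while $\varrho\le d(x,a_K)\le21\varrho/20$. This would put $x$ in $A_K'$.

For $j\ge5$, put $t=2^{-j}$ and $T_j=\{x\in T:t/2<d_P(x)\le t\}$. Let $x_1,\dots,x_{k_j}$ be a maximal $50t$-separated subset of $T_j$. Then $\int_{T_j}d_P^{-m}\le C_mk_j$. By (6), there are $q_i,q_i'\in P\cap\overline B(x_i,21t)$ with $t/40\le d(q_i,q_i')\le20t$.

Let $\sigma(t)$ be the largest cardinality of a $t$-separated subset of $P$. Take a $32t$-separated set $S\subset P$ of cardinality $\sigma(32t)$. If both $q_i$ and $q_i'$ were within $t/128$ of $S$, they would be that close to the same point of $S$, contradicting $d(q_i,q_i')\ge t/40$. For each $i$, add to $S$ one of the two that is at distance at least $t/128$ from $S$. The added points are $8t$-separated. Hence
$$
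k_j\le\sigma(2^{-j-7})-\sigma(2^{-j+5}).
$$
This telescopes to $\sum_jk_j\le12\,\#P$. The region $d_P>2^{-5}$ contributes at most $C_m$, which proves (5).

**Step 3: making the map radial on the necks.** On $A_K$, use polar coordinates $(t,\theta)$ about $a_K$. Fix $\theta_0$ and put $\gamma_K(t)=v(t,\theta_0)$. Since $m\ge2$, the geodesic sphere of radius $t$ is connected, with intrinsic diameter at most $\pi t$. By (4),
$$
|v(t,\theta)-\gamma_K(t)|\le\iota,\qquad|\gamma_K'(t)|\le\iota/t .
$$
Choose a cutoff $0\le\psi_K(t)\le1$ that equals $1$ on $A_K'$, vanishes on the boundary spheres of $A_K$ of positive radius, and satisfies $|\psi_K'|\le2/t$. Set
$$\tilde v=\Pi\big(v+\psi_K(\gamma_K-v)\big)\quad\text{on each }A_K,$$
and $\tilde v=v$ elsewhere. This map is continuous and homotopic to $v$. It satisfies $|D\tilde v|\le C/d_P$, and it depends only on $t$ on each $A_K'$.

If $K$ is a singleton, $A_K'\cup K$ is a ball on which $\tilde v$ factors through an interval. By a homotopy relative to its boundary, make $\tilde v$ constant on this ball. Now $\tilde v$ is Lipschitz, and $\int_T|D\tilde v|^m\le C\,\#P$ by (5).

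**Step 4: stretching.** Let $K$ be a cluster with $\alpha_K>0$. The coordinates $(\tau,\theta)$, with $\tau=\log\tan(t/2)$, identify $\mathbb S^m\setminus\{\pm a_K\}$ conformally with $\mathbb R\times\mathbb S^{m-1}$. In them, $A_K'=\{\tau_0<\tau<\tau_1\}$.

For $\lambda\ge1$, let $\phi$ be the piecewise affine homeomorphism of $\mathbb R$ that is the identity on $[\tau_1,\infty)$, has slope $1/\lambda$ on $\phi^{-1}([\tau_0,\tau_1])$, and has slope $1$ elsewhere. The map $\Phi(\tau,\theta)=(\phi(\tau),\theta)$ is a bi-Lipschitz homeomorphism of $\mathbb S^m$ homotopic to the identity.

Composing with $\Phi$ changes nothing outside $B(a_K,\beta_K/8)$. It preserves the $m$-energy coming from the inner cap, by conformal invariance. It multiplies the energy coming from $A_K'$ by $\lambda^{1-m}$, since the map is radial there.

Perform this operation for all such $K$, in order of increasing $\beta_K$. An annulus not yet treated is connected and disjoint from $A_K'$. Its diameter is at least $\beta_K/4>16\alpha_K$, so it cannot lie in the inner cap. It therefore lies outside $B(a_K,\beta_K/8)$ and is unaffected. The final map has energy
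$$
\int_T|D\tilde v|^m+\lambda^{1-m}\sum_K\int_{A_K'}|D\tilde v|^m .
$$
Let $\lambda\to\infty$. ∎

### 2.3 Conclusion

Apply Lemma 6 with $r=1$. If $P=\emptyset$, then $v$ is within $C_m\delta$ of a constant, so $\mathcal E[f]=0$. Otherwise $\min\{1,d_P\}\ge d_P/\pi$, and Proposition 7 applies. In both cases
$$
\mathcal E[f]\le C\,\#P, \tag{7}
$$
where $P$ is the set of centres of a family of disjoint bad balls.

We use Nguyen's Poincaré inequality [N2, Theorem 1], with exponent equal to the dimension. It states that for a measurable real function $g$ on a ball $B\subset\mathbb R^m$ and any $\varepsilon>0$,
$$
\frac1{|B|^2}\int_B\int_B|g(x)-g(y)|^m\,dx\,dy\le C_m\big(\varepsilon^mG_\varepsilon(g|_B)+\varepsilon^m\big).
$$
Apply it to the components of $f$ in stereographic coordinates centred on a bad ball $B$. These coordinates are uniformly bi-Lipschitz on $B$. For $\varepsilon\le\varepsilon_0(m,N)$ we obtain $\varepsilon^mG_\varepsilon(f|_B)\ge c$. Summing over the disjoint balls in (7) gives the first inequality of Theorem 4.

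With $p=m/s$, formula (1) now gives the second inequality:
$$
E_{s,p}(f)\ge c\,\mathcal E[f]\;p\int_0^{\varepsilon_0}\varepsilon^{p-m-1}d\varepsilon=\frac{c\,\varepsilon_0^{p-m}}{1-s}\,\mathcal E[f].
$$

For the converse we recall an argument from [N1]. Let $g\in W^{1,m}(\Omega,N)$, where $\Omega$ is a sphere or a cube, and let $M$ be the maximal function of $|Dg|$. Then $|g(x)-g(y)|\le C|x-y|(M(x)+M(y))$ a.e. Integrating the kernel of $G_\varepsilon$ over $|x-y|\ge c\varepsilon/M(x)$, and using the maximal theorem and (1), gives
$$
\varepsilon^mG_\varepsilon(g)\le C\int|Dg|^m,\qquad(1-s)E_{s,m/s}(g)\le C^{1/s}\int|Dg|^m. \tag{8}
$$
This completes the proof of Theorem 4. It also proves the inclusion stated in Theorem 1. ∎

## 3. Proof of Theorem 1

### 3.1 The targets

Let $X\subset\mathbb R^{m+1}$ be the set of points with at least one integer coordinate, and let $Z=(\mathbb Z+\frac12)^{m+1}$. We use only two properties of $N$.

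**(a)** There is a homomorphism $\chi:\pi_m(N)\to\mathbb Z$, invariant under the action of $\pi_1(N)$, with $|\chi(f)|\le C\mathcal E[f]^{1+1/m}$.

**(b)** There is a $\mathbb Z^{m+1}$-periodic Lipschitz map $w:X\to N$ with $\chi(w|_{\partial[0,1]^{m+1}})\ne0$.

*The sphere.* Take $\chi=H$, so that (a) is (2). Let $\varphi:\mathbb R^{2k}\to\mathbb S^{2k}$ be Lipschitz and periodic, constant on the boundaries of the unit lattice cubes, and of degree one on each cube. For $(x',x'')\in X\subset\mathbb R^{2k}\times\mathbb R^{2k}$, set $w=\varphi(x')$ if $x''$ has an integer coordinate, and $w=\varphi(x'')$ if $x'$ has one. On $\partial[0,1]^{4k}$ this is the Whitehead square of the identity, whose Hopf invariant is $\pm2$ [W, XI.2.5].

*The connected sum.* View $N$ as the double of
$$Y=\Big(\mathbb R^{m+1}\setminus\bigcup_{z\in Z}B(z,\tfrac14)\Big)\Big/\mathbb Z^{m+1}.$$
Given $g:\mathbb S^m\to N$, compose it with the Lipschitz folding map $N\to Y$. Since $m\ge2$, the result lifts to a map $\tilde g$ into $\mathbb R^{m+1}\setminus\bigcup_zB(z,\frac14)$. Let $\omega(y)$ be the winding number of $\tilde g$ about $y$, and put $\chi(g)=\sum_{z\in Z}\omega(z)$. This is independent of the lift, invariant under free homotopy, and additive.

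For Lipschitz $g$ and a test field $\xi$, Stokes' theorem gives $\int\omega\operatorname{div}\xi=\int_{\mathbb S^m}\tilde g^*(\xi\lrcorner\,dy)$. So $\omega$ has total variation at most $C\int|Dg|^m$. It is integer-valued and constant on each $B(z,\frac14)$. The Sobolev inequality for $BV$ therefore yields
$$
|\chi(g)|\le C\int|\omega|^{1+1/m}\le C\Big(\int|Dg|^m\Big)^{1+1/m}.
$$
This proves (a). For (b), take the quotient map $X\to Y\subset N$.

In both cases, extend $w$ to each unit cube so that it is constant on rays from the centre. Then $w$ is locally Lipschitz off $Z$, and $|Dw|\le C/\operatorname{dist}(\cdot,Z)\in L^m_{\rm loc}(\mathbb R^{m+1})$.

An axis-parallel cube $Q$ of integer side $R$, with $\partial Q\cap Z=\emptyset$, contains $R^{m+1}$ points of $Z$. Additivity of $\chi$ gives
$$
|\chi(w|_{\partial Q})|\ge R^{m+1}. \tag{9}
$$

### 3.2 Only atoms can change the invariant

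The next statement is a concentration lemma in the spirit of P.-L. Lions.

**Lemma 8.** *Let $f_j,f\in C(\mathbb S^m,N)$ with $f_j\to f$ a.e. Let $\mu_j$ be finite measures such that $\mu_j(B)\ge1$ whenever $B$ is bad for $f_j$. If $\mu_j\rightharpoonup\mu$, then*
$$
\limsup_j|\chi(f_j)-\chi(f)|\le C\sum_x\mu(\{x\})^{1+1/m}.
$$

*Proof.* Let $a_1,\dots,a_l$ be the points with $M_i:=\mu(\{a_i\})\ge1$. Choose $r\le1/4$ such that:

* the balls $\overline B(a_i,4r)$ are disjoint and have $\mu$-measure less than $2M_i$;
* $|f(x)-f(y)|\le\delta/2$ whenever $d(x,y)\le8r$.

For large $j$, every bad ball of $f_j$ of radius at most $r$ lies in some $B(a_i,r)$. Indeed, suppose that exceptions $B(x_j,t_j)$ exist along a subsequence, with $x_j\to x$ and $t_j\to t$. If $t>0$, dominated convergence gives $\operatorname{MO}(f,B(x,t))\ge\delta$, which is impossible. If $t=0$, then $\mu(\{x\})\ge1$. So $x$ is some $a_i$, again a contradiction.

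Apply Lemma 6 to $f_j$ with this $r$, obtaining $P_j$ and $v_j$. For large $j$, the set $P_{ij}=\{a_i\}\cup(P_j\cap B(a_i,r))$ satisfies
$$\#P_{ij}\le1+\mu_j(B(a_i,r))\le3M_i.$$
Outside $\bigcup_iB(a_i,2r)$ we have $v_j=\Pi(F_j(\cdot,r/3))$. Since $F_j(\cdot,r/3)\to F(\cdot,r/3)$ uniformly, $|v_j-f|\le2\delta$ there for large $j$.

Let $0\le\psi_i\le1$ equal $1$ on $B(a_i,2r)$ and $0$ outside $B(a_i,3r)$, with $|D\psi_i|\le1/r$. The maps
$$
g_{ij}=\Pi\big(f(a_i)+\psi_i\,(v_j-f(a_i))\big)
$$
are well defined on $\mathbb S^m$ and satisfy $|Dg_{ij}|\le C_m\delta/d_{P_{ij}}$. Proposition 7 and (a) give $|\chi(g_{ij})|\le CM_i^{1+1/m}$.

A similar cutoff produces $\bar f\in C(\mathbb S^m,N)$, within $\delta$ of $f$, that equals $f(a_i)$ on each $B(a_i,3r)$. Replace $\bar f$ by $g_{ij}$ on these balls. The resulting map is within $C_m\delta$ of $v_j$, hence homotopic to $f_j$. Its class is that of $\bar f$ plus $\pi_1$-translates of the classes of the $g_{ij}$. Hence $\chi(f_j)=\chi(f)+\sum_i\chi(g_{ij})$. ∎

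### 3.3 A gradient that restricts to hypersurfaces

Call a Borel function $\rho\geq0$ a *gap gradient* of $u$ if, for all $x,y$,
$$
|u(x)-u(y)|>\delta/2\quad\Longrightarrow\quad\rho(x)+\rho(y)\ge|x-y|^{-1}.
$$
Like Hajłasz's gradient [H], it restricts to arbitrary subsets. We need two facts.

**(i)** *A continuous $u:I^n\to N$ has a gap gradient with $\int\rho^m\le CG_{\delta/4}(u)$.*

Take
$$
\rho(x)^m=C\int_{\{z\in I^n:\ |u(z)-u(x)|>\delta/4\}}\frac{dz}{|x-z|^{n+m}} .
$$
Suppose $|u(x)-u(y)|>\delta/2$, and put $r=|x-y|$. Each $z\in I^n\cap B(x,r)$ contributes at least $(2r)^{-n-m}$ to the integrand at $x$ or at $y$. This set has measure at least $cr^n$. So $\rho(x)^m+\rho(y)^m\ge r^{-m}$ if $C$ is large enough.

**(ii)** *If $\rho$ is a gap gradient of $f:\mathbb S^m\to N$, then $\int_B\rho^m\ge c$ for every bad ball $B$.*

Average the inequality
$$|f(x)-f(y)|\le\delta/2+(\operatorname{diam}N)\,|x-y|\,(\rho(x)+\rho(y))$$
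over $B\times B$, and apply Hölder's inequality.

**Proposition 9.** *Let $\ell=2^J$ and $\Omega=[0,2\ell]^{m+1}$. If $u_j\in C(\Omega,N)$ have gap gradients $\rho_j$ and $u_j\to w$ a.e., then*
$$
\liminf_j\int_\Omega\rho_j^m\ge cJ\ell^{m+1},
$$
*with $c>0$ independent of $J$.*

*Proof.* We may assume that the lower limit $L$ is finite. For $a\in(0,1)^{m+1}$, let $X_a=(a+X)\cap\Omega$. For Borel $g\ge0$,
$$
\int_{(0,1)^{m+1}}\int_{X_a}g\,d\mathcal H^m\,da=(m+1)\int_\Omega g .
$$
By Fubini and Fatou, we can choose $a$ and a subsequence such that $X_a\cap Z=\emptyset$, $u_j\to w$ a.e. on $X_a$, and
$$\rho_j^m\mathcal H^m|_{X_a}\rightharpoonup\mu,\qquad\mu(X_a)\le(m+1)L.$$
Write $\mu_x=\mu(\{x\})$.

Let $Q\subset\Omega$ be an axis-parallel cube of side $R$ with vertices in $a+\mathbb Z^{m+1}$. Then $\partial Q\subset X_a$. Also $\chi(u_j|_{\partial Q})=0$, because $u_j$ is continuous on $Q$.

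The radial parametrization $\Lambda:\mathbb S^m\to\partial Q$ is $CR$-Lipschitz, with $(C/R)$-Lipschitz inverse. Thus $CR\,\rho_j\circ\Lambda$ is a gap gradient of $u_j\circ\Lambda$. By (ii), a fixed multiple of the measure $(R\rho_j\circ\Lambda)^m\,d\theta$ gives mass at least $1$ to each bad ball of $u_j\circ\Lambda$. Its pushforward under $\Lambda$ is at most $C\rho_j^m\mathcal H^m|_{X_a}$, so any weak limit pushes forward to at most $C\mu$.

Lemma 8, along a further subsequence, and (9) give $R^{m+1}\le C\sum_{x\in\partial Q}\mu_x^{1+1/m}$. We may take $C\ge1$ and truncate the terms:
$$
R^{m+1}\le C\sum_{x\in\partial Q}\min\{\mu_x^{1+1/m},R^{m+1}\}.
$$
For each integer $1\le R\le\ell$ there are at least $\ell^{m+1}$ such cubes. Any point lies on the boundaries of at most $CR^m$ of them. Summing over these cubes gives
$$
\ell^{m+1}\le C\sum_x\min\{\mu_x^{1+1/m}/R,\ R^m\}.
$$
Now sum over $R=1,2,4,\dots,2^J$. For each $x$, splitting the sum at $R=\mu_x^{1/m}$ gives two geometric series, with total at most $C\mu_x$. Hence $J\ell^{m+1}\le C\sum_x\mu_x\le CL$. ∎

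### 3.4 The counterexample

For $i\ge1$, let $\ell_i=2^{4^i}$ and $r_i=2^{-i}\ell_i^{-m}$. Since $\sum_i8r_i<1$, there are disjoint cubes $x_i+(-4r_i,4r_i)^{m+1}$ in $I^{m+1}$. Fix $\zeta\in C_c^\infty((-4,4)^{m+1})$ equal to $1$ on $[-3,3]^{m+1}$, and put
$$
\Theta_i(x)=\frac{\ell_i}{r_i}\,\zeta\Big(\frac{x-x_i}{r_i}\Big)(x-x_i).
$$
We average over translations, as in the Federer–Fleming argument. By periodicity of $w$,
$$
\int_{I^{m+1}}\sum_i\int|Dw|^m(z+\Theta_i(x))\,|D\Theta_i(x)|^m\,dx\,dz\le C\sum_i\ell_i^mr_i<\infty .
$$
By Sard's theorem, we can choose $z\in I^{m+1}$ such that the inner sum is finite and $Z-z$ consists of regular values of every $\Theta_i$. Each $w(z+\Theta_i)$ is then bounded and locally Lipschitz off a finite set, with gradient in $L^m$. It therefore lies in $W^{1,m}$. The supports of the $\Theta_i$ are disjoint, so
$$
u=w\Big(z+\sum_i\Theta_i\Big)\in W^{1,m}(I^{m+1},N).
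$$
Extend $u$ to $I^n$ so that it is independent of the remaining variables.

Suppose that $u_j\in C(I^n,N)$, $u_j\to u$ a.e., and $\liminf_jG_{\delta/4}(u_j)<\infty$. Take gap gradients $\rho_j$ from (i). By Fubini and Fatou, there is a slice $I^{m+1}\times\{x''\}$ on which $u_j\to u$ a.e. and $L:=\liminf_j\int\rho_j^m<\infty$.

On this slice, use the variable $y=z+(\ell_i/r_i)(x-x_i)$. Then $u=w(y)$ for $y\in[0,2\ell_i]^{m+1}$. Gap gradients are multiplied by $r_i/\ell_i$, so the integrals of their $m$-th powers are multiplied by $\ell_i/r_i$. Proposition 9 gives
$$
L\ge c\,\frac{r_i}{\ell_i}\,4^i\ell_i^{m+1}=c\,2^i\qquad\text{for every }i,
$$
a contradiction. This proves Theorem 1 with $\varepsilon=\delta/4$. ∎

By (8), the same map is also a counterexample in $W^{1,m}$.

## 4. Proof of Theorem 2

We approximate $u$ by maps that factor through the dyadic tree. Write $E=E_{1/p,p}$.

### 4.1 Paths in the tree

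Let $\mathcal D_k$ be the closed dyadic subcubes of $[0,1]^n$ of side $2^{-k}$. With $Q^*=3Q\cap I^n$, set
$$
o(Q)^p=\frac1{|Q^*|^2}\int_{Q^*}\int_{Q^*}|u(x)-u(y)|^p\,dx\,dy,\qquad e_k=2^{-k(n-1)}\sum_{Q\in\mathcal D_k}o(Q)^p .
$$
By bounded overlap, $e_k\le C2^{k(n+1)}\iint_{|x-y|\le C2^{-k}}|u(x)-u(y)|^p$. Hence
$$
\sum_ke_k\le CE(u),\qquad\text{and consequently}\qquad\liminf_{J\to\infty}Je_J=0. \tag{10}
$$

Let $y_Q\in N$ be a point nearest to the mean of $u$ over $Q$. Since $u$ takes values in $N$, we have $\int_Q|u-y_Q|^p\le C|Q|\,o(Q)^p$. The geodesic distance $d_N$ is comparable to the Euclidean distance on $N$. So if $Q'$ is a child of $Q$, or an adjacent cube of the same size, then
$$
d_N(y_Q,y_{Q'})\le C\,o(Q). \tag{11}
$$
For each parent and child, fix a constant-speed minimizing geodesic between their points. For $Q\in\mathcal D_J$ with ancestors $Q_0\supset\dots\supset Q_J=Q$, concatenate these geodesics into a path $\gamma_Q:[0,J]\to N$ with $\gamma_Q(k)=y_{Q_k}$. If $Q$ and $Q'$ have a common ancestor in $\mathcal D_k$, then $\gamma_Q=\gamma_{Q'}$ on $[0,k]$.

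### 4.2 The approximating maps

Fix $J\ge1$. Put $h=2^{-J}$ and $D=\{h,2h,\dots,1-h\}$. Each $a\in D$ is the midpoint of a unique dyadic interval, whose generation we call $k(a)$. Note that $k(a)<J$. Define $\lambda:[0,1]\to[0,J]$ by
$$
\lambda(t)=\max\{k(a),\,4J+\log_2|t-a|\}\quad\text{if }|t-a|\le h^3\text{ for some }a\in D,
$$
and $\lambda=J$ elsewhere. This function is $Ch^{-4}$-Lipschitz. Set
$$
U_J(x)=\gamma_Q\big(\min_i\lambda(x_i)\big),\qquad x\in Q\in\mathcal D_J .
$$
This is well defined. Indeed, let $x\in Q\cap Q'$. For each coordinate $i$ in which $Q$ and $Q'$ differ, $x_i\in D$ and $\lambda(x_i)=k(x_i)$. The two cubes have a common ancestor whose generation is the least of these $k(x_i)$, so the two formulas agree. Thus $U_J$ is a $Ch^{-4}$-Lipschitz map into $N$.

Outside a set of total measure $Ch^2$, we have $U_J=y_Q$ on each $Q\in\mathcal D_J$. Therefore
$$
\|U_J-u\|_{L^p}^p\le Ch(e_J+h).
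$$
In particular $U_J\to u$ in $L^p$, and by the triangle inequality
$$
\iint_{|x-y|\ge h/4}\frac{|U_J(x)-U_J(y)|^p}{|x-y|^{n+1}}\,dx\,dy\le CE(u)+C(e_J+h). \tag{12}
$$

### 4.3 Short-range interactions

For $|x-y|<h/4$, pass from $x$ to $y$ one coordinate at a time, and integrate the kernel over the $n-1$ unused variables. This bounds the remaining part of $E(U_J)$ by a sum over the coordinate directions. By symmetry it suffices to estimate $\int_{I^{n-1}}\mathcal I(x')\,dx'$, where
$$
\mathcal I(x')=\iint_{|t-t'|<h/4}\frac{|v(t)-v(t')|^p}{|t-t'|^2}\,dt\,dt',\qquad v=U_J(\cdot,x').
$$

*Exceptional lines.* The points $x'$ having a coordinate within $h^3$ of $D$ form a set of measure at most $Ch^2$. On any line, $v$ is bounded and $Ch^{-4}$-Lipschitz. Its variation is at most $CJ/h$, since $\lambda$ has at most $C/h$ intervals of monotonicity and each $\gamma_Q$ has length at most $CJ$. As $p>1$,
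$$
\mathcal I(x')\le C\int_0^1\frac Jh\,\tau\,\min\{1,h^{-4}\tau\}^{p-1}\frac{d\tau}{\tau^2}\le\frac{CJ^2}h .
$$
These lines contribute at most $CJ^2h$.

*Other lines.* Here $\lambda(x_i)=J$ for all $i\ge2$. A pair $t,t'$ contributes to $\mathcal I(x')$ only if both points lie in $(a-h/2,a+h/2)$ for some $a\in D$.

Fix $a$. Let $Q^\pm\in\mathcal D_J$ be the cubes on the line to the right and left of $a$, with ancestors $Q^\pm_k$. Put $b_k=o(Q_k^+)+o(Q_k^-)$. For $0<t<h/2$,
$$
v(a\pm t)=\Gamma^\pm(4J+\log_2t),\qquad\Gamma^\pm(\sigma)=\gamma_{Q^\pm}\big(\min\{J,\max\{k(a),\sigma\}\}\big).
$$
The cubes $Q_k^\pm$ are equal or adjacent. By (11):

* on $(-\infty,k(a)]$, the maps $\Gamma^\pm$ are constant and equal;
* on $[k,k+1]$ with $k(a)\le k<J$, we have $|(\Gamma^\pm)'|+|\Gamma^+-\Gamma^-|\le Cb_k$;
* on $[J,\infty)$, they are constant and differ by at most $Cb_J$.

For pairs on the same side of $a$, the logarithmic substitution turns the kernel into $\kappa(\sigma-\sigma')$, where $\kappa(\tau)=(\ln2)^2\,2^\tau/(2^\tau-1)^2$. Their contribution is at most
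$$
\|(\Gamma^\pm)'\|_{L^p}^p\int_{\mathbb R}|\tau|^p\kappa(\tau)\,d\tau\le C\sum_{k=k(a)}^{J-1}b_k^p .
$$
The integral converges because $p>1$.

For pairs $a+t$ and $a-t'$ on opposite sides, insert the value $v(a+t')$. Use $t+t'\ge|t-t'|$ and $\int_0^\infty(t+t')^{-2}dt=1/t'$. Their contribution is at most a constant times the same-side bound, plus
$$
C\int_0^{h/2}|v(a+t)-v(a-t)|^p\frac{dt}t\le C\int_{-\infty}^{3J}|\Gamma^+-\Gamma^-|^p\,d\sigma\le C\sum_{k=k(a)}^{J-1}b_k^p+CJb_J^p .
$$

A given cube occurs as $Q_k^\pm$ with $k\ge k(a)$ only if $a$ is an endpoint or the midpoint of its first side. A cube of $\mathcal D_k$ meets the line for a set of $x'$ of measure $2^{-k(n-1)}$. Summing over $a$ and integrating in $x'$ therefore gives at most $C\sum_{k<J}e_k+CJe_J$.

Together with (12) and (10), this shows that
$$
E(U_J)\le CE(u)+CJe_J+CJ^2\,2^{-J}.
$$
By (10), the last two terms tend to zero along a subsequence. Along a further subsequence, $U_J\to u$ a.e.

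Finally, extend $U_J$ by reflection, mollify, and compose with $\Pi$. This approximates $U_J$ uniformly by smooth $N$-valued maps with bounded Lipschitz constants, hence also in $W^{1/p,p}$. A diagonal sequence proves Theorem 2. ∎
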